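# Control of Unknown Hidden-State Systems Without Observability: Data-Driven Extrapolation and Sample Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines, up to a constant factor in the exponent, how many experiments are needed to control an unknown time-invariant partially observable Markov decision process (POMDP) when nothing is assumed about its observability. Available guarantees either grow exponentially with the horizon or depend on a conditioning constant that can be arbitrarily bad. We first show that the behavior of a system with $n$ hidden states, over any horizon $H$ and under every feedback policy, depends in a Lipschitz way on its behavior over the first $4n-1$ steps. The Lipschitz constant is $n^{O(n)}H^{2n-1}$ for all systems. We then use short experiments with random inputs to compute an $\varepsilon$-optimal policy from $(mH)^{O(n)}p\,\varepsilon^{-2}$ episodes, up to a logarithm, where $m$ and $p$ count the inputs and outputs. A lower bound for adaptive learners shows that the factor $(mH)^{\Theta(n)}$ is necessary for long horizons. The exponential cost of partial observation is thus governed by the number of states, and the dependence on the horizon is polynomial. We apply the result to systems that cannot be reset.

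## I. Introduction

This paper studies the control of an unknown stochastic system whose state takes finitely many values and is not measured. The controller may use its entire input-output history, and it must be designed from experiments alone. Such problems arise in robotics, in medical treatment, and in the operation of service platforms. We ask whether a number of experiments *polynomial in the horizon* suffices for *every* time-invariant system with a given number of states.

Model identification cannot answer this question. Two states may produce almost the same outputs for a long time, so no amount of data determines the parameters uniformly over all systems. We instead follow the principle that Bianchin, Vaquero, Cortés, and Dall'Anese [1] develop for linear systems. They compute the steady-state response from short, persistently exciting, transient data without identifying the system, and they track how errors in the data enter the result. We prove that this principle holds for hidden-state systems under arbitrary feedback, with an error bound that needs no observability.

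**Related Work.** For general POMDPs, Kearns, Mansour, and Ng [2] give sample bounds that are exponential in the horizon and independent of the number of states. Even-Dar, Kakade, and Mansour [3] obtain the same trade-off without resets. These works leave open the opposite trade-off, polynomial in the horizon and exponential in the number of states. The exponential lower bounds in [4], [5] do not exclude it. Their dynamics change at every step, so a time-invariant realization has a number of states proportional to the horizon.

Polynomial bounds are known for revealing or observable POMDPs [5]–[7] and for well-conditioned predictive state representations [8], [9]. They deteriorate without limit as the relevant conditioning constant vanishes. Such constants have been removed for latent MDPs [10], whose hidden variable is frozen during an episode, and for uncontrolled models that can be queried conditionally on any history [11]. To our knowledge, no previous bound for general time-invariant POMDPs is both polynomial in the horizon and free of conditioning constants.

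With exact data, short experiments are known to determine long ones. This is the fundamental lemma for linear systems [12], and the equivalence theorem for probabilistic automata [13]. The robust form of the fundamental lemma in [14] has system-dependent constants.

The closest work to ours is by Dann, Mansour, Mohri, Sekhari, and Sridharan [15]. They extrapolate the rewards of a fixed memoryless policy in a low-rank MDP by the Cayley–Hamilton theorem, at a cost exponential in the rank, and they prove a lower bound of the same type. Their argument concerns powers of one matrix. History-dependent policies, which are needed for optimality in a POMDP, produce adaptively chosen products of noncommuting matrices. Our estimate for these products is related to Bochi's inequalities [16] and to the growth bounds studied in [17].

**Contributions.** We make four contributions. First, we prove that a discrepancy between two $n$-state systems over $4n-1$ steps is amplified by at most $n^{O(n)}H^{2n-1}$ over $H$ steps, under any policy. The exponent of $H$ is optimal up to an additive constant of two. Second, we derive a learning method whose experiments are short and nonadaptive. Third, we show that adaptive experiments of full length can improve the exponent of its sample complexity by at most a constant factor, provided the horizon is long and there are at least $11n\log H$ outputs. Fourth, we obtain a learning time polynomial in the horizon for connected systems without resets. Our results concern the amount of data, and we do not claim computational efficiency.

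**Organization.** Section II collects notation and Section III states the problem. Section IV proves the extrapolation bound, which Section V uses to synthesize a controller. Section VI gives the lower bound, Section VII treats systems without resets, and Section VIII concludes.

## II. Preliminaries

**Notation.** We write $\mathbf 1$ for the vector of ones and $\log$ for the natural logarithm. Inequalities between seminorms are pointwise. For a vector $t$ of positive weights, $\|v\|_t:=\sum_i t_i|v_i|$, so that $\|\cdot\|_{\mathbf 1}$ is the $\ell_1$ norm.

**Histories and Policies.** Let $\mathcal U$ and $\mathcal Y$ be finite sets of $m\ge2$ inputs and $p$ outputs. A history of length $|w|=k$ is a sequence $w=(u_1,y_1,\dots,u_k,y_k)$. A policy $\pi$ assigns to each history a distribution for the next input, and we set
$$\pi(w):=\prod_{l=1}^k\pi(u_l\mid u_1,y_1,\dots,u_{l-1},y_{l-1}).$$

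Let $\{M_{uy}\}$ be linear maps on a finite-dimensional real vector space, and let $M_w:=M_{u_ky_k}\cdots M_{u_1y_1}$. For a seminorm $q$, define the seminorm
$$(\mathcal Tq)(v):=\max_{u}\sum_{y}q(M_{uy}v).$$
The operator $\mathcal T$ is monotone, subadditive, and positively homogeneous in $q$. Conditioning on $(u_1,y_1)$ and using induction on $k$ gives the dynamic programming identity
$$(\mathcal T^kq)(v)=\max_\pi\sum_{|w|=k}\pi(w)\,q(M_wv). \tag{1}$$

**Convex Geometry.** We use the following classical result.

**Theorem II.1** ***(John [18]).*** For every norm $q$ on a real space of dimension $d$, there is a Euclidean norm $|\cdot|$ with $q\le|\cdot|\le\sqrt d\,q$.

## III. Problem Formulation

We first state the learning problem and then reduce it to a question about input-output behavior.

### A. Finite-Horizon Control of Hidden-State Systems

A system $\theta=(\mu,\{M_{uy}\})$ has a hidden state $x_k\in\{1,\dots,n\}$ with $x_0\sim\mu$. Given the past and the input $u_k$, it evolves according to
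$$\Pr(x_k=x',\,y_k=y\mid x_{k-1}=x,\,u_k=u)=M_{uy}(x',x). \tag{2}$$
Under a policy $\pi$, a history $w$ has probability $\pi(w)P_\theta(w)$, where $P_\theta(w):=\mathbf 1^{\mathsf T}M_w\mu$.

**Assumption 1** ***(Time Invariance and Order).*** The matrices in (2) do not depend on $k$, and $n$ is known.

An upper bound on the number of states is enough, since unused states can be added. We impose no rank, separation, or mixing condition.

**Remark 1** ***(Relationship with the Usual POMDP Model).*** The model with separate transition and emission kernels is a special case of (2). An output emitted before the first input is accommodated by one extra state and one extra step. Random rewards are treated as part of the output.

Fix a horizon $H\ge4n$ and a known reward $R$ that maps histories of length $H$ to $[0,1]$, such as the average of $H$ stage rewards. The value of a policy is
$$J_\theta(\pi):=\sum_{|w|=H}\pi(w)P_\theta(w)R(w).$$
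A policy is $\varepsilon$-optimal if its value is within $\varepsilon$ of the maximum over all policies.

A *learner* runs $N$ episodes of length at most $H$, each started from $\mu$, and then returns a policy. It may randomize and may choose its experiments adaptively. Let $N^\star(n,m,p,H,\varepsilon)$ be the least $N$ such that, for every $R$, some learner returns an $\varepsilon$-optimal policy with probability at least $2/3$ on every system.

**Problem 1.** Decide whether $N^\star$ is polynomial in $H$, $m$, $p$, and $1/\varepsilon$ for each fixed $n$. If so, determine how the degree grows with $n$.

### B. Reformulation in Terms of Behaviors

Define the distance between two systems over $k$ steps by
$$\Delta_k(\theta,\theta'):=\max_\pi\sum_{|w|=k}\pi(w)\,|P_\theta(w)-P_{\theta'}(w)|.$$
Since $R\in[0,1]$, we have $|J_\theta(\pi)-J_{\theta'}(\pi)|\le\Delta_H(\theta,\theta')/2$. Hence a policy $\hat\pi$ that is optimal for a surrogate $\hat\theta$ satisfies
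$$J_\theta(\hat\pi)\ge\max_\pi J_\theta(\pi)-\Delta_H(\theta,\hat\theta). \tag{3}$$
Three difficulties remain.

- **(Ch1)** The parameters of $\hat\theta$ need not be close to those of $\theta$, so $\Delta_H$ must be bounded through observable quantities alone.
- **(Ch2)** These quantities must be estimated from finite data, for all policies at once.
- **(Ch3)** Long adaptive experiments might be far more informative than short random ones.

Sections IV, V, and VI address them in this order.

## IV. Extrapolation of Long-Horizon Behavior from Short Experiments

To resolve (Ch1), we compare two norms. One measures a discrepancy over the whole future, and the dynamics do not expand it. The other discounts the future heavily, and the dynamics expand it at a bounded rate. The ratio of the two norms is not controlled, so we need an estimate that does not involve it.

### A. Growth of Products in Two Norms

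**Lemma IV.1** ***(Uniform Polynomial Growth).*** Let $q_0,q_1$ be norms on a space of dimension $d\ge1$. Suppose that $\mathcal Tq_0\le q_0$ and $\mathcal Tq_1\le\lambda q_1$, with $\lambda\ge1$. Then, for all $k\ge1$,
$$\mathcal T^kq_1\le e\,d^2\,(2d^2\lambda k)^{d-1}\,q_1. \tag{4}$$

*Proof.* Fix $k$, and set $K:=2d^2\lambda k$ and $\eta:=d^2\lambda/K=1/(2k)$. We proceed in four steps.

*(1 – A Common Basis)* Apply Theorem II.1 to $q_0$ and $q_1$, and diagonalize the two Euclidean norms simultaneously. This gives a basis $e_1,\dots,e_d$ that is orthonormal for the second and orthogonal for the first, with lengths $0<s_1\le\dots\le s_d$ in the first. Comparing the $\ell_2$ and $\ell_1$ norms in these coordinates gives
$$q_0\le\|\cdot\|_s\le d\,q_0,\qquad q_1\le\|\cdot\|_{\mathbf 1}\le d\,q_1. \tag{5}$$
In particular, for every $u$ and $j$,
$$\sum_y\|M_{uy}e_j\|_{\mathbf 1}\le d\lambda\,q_1(e_j)\le d\lambda. \tag{6}$$

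*(2 – Compression of the Scales)* Define weights $t$ by $t_1=1$ and $t_{i+1}/t_i=\min\{s_{i+1}/s_i,\,K\}$. Thus $1\le t_i\le K^{d-1}$. Split $\{1,\dots,d\}$ into consecutive blocks by cutting wherever $s_{i+1}/s_i>K$. Write $i\prec j$ if $i$ lies in an earlier block than $j$. The ratio $t_i/s_i$ is nonincreasing in $i$ and constant on each block. Therefore
$$i\prec j\ \Rightarrow\ \max\Big\{\frac{s_i}{s_j},\frac{t_i}{t_j}\Big\}\le\frac1K,\qquad\quad i\not\prec j\ \Rightarrow\ \frac{t_i}{s_i}\le\frac{t_j}{s_j}. \tag{7}$$

Write $M_{uy}=B_{uy}+E_{uy}$, where $E_{uy}$ keeps the entries $(i,j)$ with $i\prec j$ and $B_{uy}$ keeps the others. By (6) and (7), for all $u$ and $v$,
$$\sum_y\|E_{uy}v\|_s\le\frac\eta d\|v\|_s,\qquad\sum_y\|E_{uy}v\|_t\le\frac\eta d\|v\|_t. \tag{8}$$

*(3 – The Triangular Part)* From $\mathcal Tq_0\le q_0$, (5), and (8), we obtain $\sum_yq_0(B_{uy}v)\le(1+\eta)q_0(v)$. Iterating, for every policy $\pi$ and every $l\ge0$,
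$$\sum_{|w|=l}\pi(w)\,q_0(B_we_j)\le(1+\eta)^ls_j.$$
The matrices $B_{uy}$ are block triangular, and hence so are their products. Thus $B_we_j$ is supported on $\{i:i\not\prec j\}$. By (7) and (5),
$$\|B_we_j\|_t\le\frac{t_j}{s_j}\|B_we_j\|_s\le d\,\frac{t_j}{s_j}\,q_0(B_we_j).$$
Expanding $v$ in the basis, we conclude that
$$\sum_{|w|=l}\pi(w)\|B_wv\|_t\le d(1+\eta)^l\|v\|_t. \tag{9}$$

*(4 – Restoring the Remaining Entries)* Fix $\pi$ and $v$, and let $g_h:=\sum_{|w|=h}\pi(w)\|M_wv\|_t$. Along a history, write $M_l$ for $M_{u_ly_l}$, and define $B_l$ and $E_l$ in the same way. Telescoping gives
$$M_h\cdots M_1=B_h\cdots B_1+\sum_{l=1}^hB_h\cdots B_{l+1}\,E_l\,M_{l-1}\cdots M_1.$$
In the $l$-th term, first sum over the steps after $l$. The continuation of $\pi$ after a fixed history is a policy, so (9) applies. Then sum over step $l$ using (8). This yields
$$g_h\le d(1+\eta)^hg_0+\eta\sum_{l=1}^h(1+\eta)^{h-l}g_{l-1}.$$
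Since
$$\eta\sum_{l=1}^h(1+\eta)^{h-l}(1+2\eta)^{l-1}=(1+2\eta)^h-(1+\eta)^h,$$
induction gives $g_h\le d(1+2\eta)^hg_0$. In particular, $g_k\le e\,d\,\|v\|_t$. Finally, $q_1\le\|\cdot\|_t\le dK^{d-1}q_1$, and (4) follows from (1). ∎

The lemma replaces the uncontrolled ratio $s_d/s_1$ by $K^{d-1}$. Its constants do not depend on the number of inputs or outputs.

### B. A Robust Fundamental Lemma

**Theorem IV.2** ***(Short Experiments Control All Horizons).*** For any two systems $\theta,\theta'$ with $n$ states and every $H\ge1$,
$$\Delta_H(\theta,\theta')\le32n^2\,(256\,n^5H)^{2n-1}\,\Delta_{4n-1}(\theta,\theta'). \tag{10}$$

*Proof.* *(1 – The Difference System)* Let $d:=2n$. On $\mathbb R^d$, take the block diagonal matrices $\operatorname{diag}(M_{uy},M'_{uy})$, their operator $\mathcal T$, and the seminorm $q(v):=|\mathbf 1^{\mathsf T}v|$. By (1),
$$\Delta_k(\theta,\theta')=(\mathcal T^kq)(\mu,-\mu').$$
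For each $u$, the matrices are nonnegative and their sum over $y$ is column stochastic. Hence $q\le\mathcal Tq$ and $\mathcal T\|\cdot\|_{\mathbf 1}\le\|\cdot\|_{\mathbf 1}$. The sequence $\mathcal T^kq$ is therefore nondecreasing and bounded by $\|\cdot\|_{\mathbf 1}$.

*(2 – Two Norms)* With $\lambda:=4d^3$, define
$$q_0:=\lim_{k\to\infty}\mathcal T^kq,\qquad q_1:=\sum_{k\ge0}\lambda^{-k}\mathcal T^kq.$$
These are finite seminorms with $\mathcal Tq_0=q_0$ and $\mathcal Tq_1\le\lambda q_1$. They have the same kernel, and this kernel is invariant under all the matrices because $\mathcal Tq_0=q_0$. If it is the whole space, both sides of (10) vanish. Otherwise, apply Lemma IV.1 on the quotient by the kernel. Since $q\le q_1$ and the constant in (4) increases with the dimension,
$$\mathcal T^kq\le e\,d^2(2d^2\lambda k)^{d-1}q_1\qquad\text{for all }k\ge1. \tag{11}$$

*(3 – Removal of the Tail)* Let $b_k:=e\,d^2(2d^2\lambda k)^{d-1}\lambda^{-k}$. Then $b_{2d}=e\,d^2/\lambda^2\le e/16$. For $k\ge2d$,
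$$\frac{b_{k+1}}{b_k}=\frac{(1+1/k)^{d-1}}{\lambda}\le\frac{\sqrt e}{4}<\frac12.$$
Thus $\sum_{k\ge2d}b_k<1/2$. In the series defining $q_1$, use monotonicity for $k<2d$ and (11) for $k\ge2d$ to obtain
$$q_1\le\tfrac43\,\mathcal T^{2d-1}q+\tfrac12\,q_1.$$
Hence $q_1\le\frac83\mathcal T^{2d-1}q$. Substituting this into (11) gives
$$\mathcal T^Hq\le8d^2(8d^5H)^{d-1}\,\mathcal T^{2d-1}q.$$
Evaluating at $(\mu,-\mu')$ proves (10). ∎

Theorem IV.2 plays the role of the data-driven steady-state formula of [1] together with its error characterization. The window length depends only on the order of the system, and no singular value appears in the bound.

**Remark 2** ***(Shorter Windows).*** Take instead $\lambda=12d^2(2d^3)^{d-1}$. Then $b_d=e/12$ and $b_{k+1}/b_k\le1/2$ for $k\ge d$, so the same proof gives
$$\Delta_H\le(2n)^{O(n^2)}H^{2n-1}\Delta_{2n-1}.$$
This is a quantitative form of the classical fact that agreement over $2n-1$ steps implies equivalence [13].

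**Example 1** ***(Sharpness of the Exponent).*** Let $n\ge2$ and $a:=2n-3$. A state labeled $j$ persists with probability $e^{-j/H}$ at each step and otherwise moves to an absorbing state. The output reports whether absorption has occurred, and the inputs have no effect. System $\theta$ uses the even labels in $\{0,\dots,a\}$ and system $\theta'$ uses the odd ones, with initial probabilities $2^{1-a}\binom aj$. Each system has $n$ states.

By the binomial theorem, the two probabilities of surviving $k$ steps differ by $2^{1-a}(1-e^{-k/H})^a$. This difference increases with $k$, so $\Delta_k=2^{2-a}(1-e^{-k/H})^a$. For every window length $L\ge1$,
$$\Delta_H/\Delta_L\ge\big(H/(2L)\big)^{2n-3}.$$
The exponent $2n-1$ in (10) therefore cannot be lowered below $2n-3$.

## V. Data-Driven Controller Synthesis

We now address (Ch2). Let $L:=4n-1$, and consider the following method.

1. Run $N$ episodes of length $L$ with independent, uniformly distributed inputs, obtaining histories $w^1,\dots,w^N$.
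2. Let $\hat\theta$ be any $n$-state system that maximizes $\prod_iP_{\hat\theta}(w^i)$.
3. Return an optimal policy $\hat\pi$ for $\hat\theta$ over the horizon $H$.

A maximizer exists by compactness. It serves only to represent the measured behavior, and its parameters may be far from the true ones.

**Theorem V.1** ***(Accuracy at Every Horizon).*** Let Assumption 1 hold, let $\delta\in(0,1)$, and set
$$\iota:=2n^2mp\log(4n^2pN+1)+\log(1/\delta).$$
With probability at least $1-\delta$, simultaneously for all $H\ge1$,
$$\Delta_H(\theta,\hat\theta)\le128n^2(256\,n^5H)^{2n-1}\sqrt{\frac{m^{4n-1}(\iota+2)}{N}}. \tag{12}$$

*Proof.* The first two steps are the standard bracketing argument for maximum likelihood [19], which is applied to POMDPs in [6].

*(1 – Brackets)* Let $f:=m^{-L}P_\theta$ and $\hat f:=m^{-L}P_{\hat\theta}$ be the laws of one episode. Put $G:=4n^2pN$. Given any system, round each of its $n+n^2mp$ parameters up to a multiple of $1/G$. Let $\bar f$ be the function obtained by using the rounded parameters in the formula for the episode law. It dominates the episode law of that system, and
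$$\sum_w\bar f(w)\le(1+n/G)(1+np/G)^L\le e^{1/N}\le1+2/N.$$
There are at most $(G+1)^{2n^2mp}=\delta e^{\iota}$ such functions.

*(2 – Hellinger Error)* By Markov's inequality and a union bound, with probability at least $1-\delta$ every $\bar f$ satisfies
$$\prod_{i=1}^N\sqrt{\bar f(w^i)/f(w^i)}\le e^{\iota}\Big(\sum_w\sqrt{\bar f(w)f(w)}\Big)^N.$$
Take the function $\bar f$ obtained from $\hat\theta$. The left side is then at least one, so $\sum_w\sqrt{\bar ff}\ge1-\iota/N$. Consequently,
$$\sum_w\big(\sqrt{\bar f}-\sqrt f\big)^2\le\frac{2\iota+2}N,\qquad\sum_w\Big(\sqrt{\bar f}-\sqrt{\hat f}\Big)^2\le\sum_w(\bar f-\hat f)\le\frac2N.$$
It follows that $\sum_w\big(\sqrt{\hat f}-\sqrt f\big)^2\le4(\iota+2)/N$.

*(3 – Change of Policy and Horizon)* For any policy, the Cauchy–Schwarz inequality and $\pi(w)\le1$ give
$$\sum_{|w|=L}\pi(w)|P_{\hat\theta}(w)-P_\theta(w)|\le2\Big(\sum_{|w|=L}\big(\sqrt{P_{\hat\theta}(w)}-\sqrt{P_\theta(w)}\big)^2\Big)^{1/2}\le4\sqrt{\frac{m^L(\iota+2)}N}.$$
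This bounds $\Delta_L(\theta,\hat\theta)$, and Theorem IV.2 gives (12). ∎

**Corollary V.2** ***(Sample Complexity).*** There is an absolute constant $C$ such that, for all $\varepsilon,\delta\in(0,1)$, the choice
$$N=\Big\lceil C\,(256\,n^5mH)^{4n}\;\frac{p}{\varepsilon^2}\,\log\frac{mp}{\varepsilon\delta}\Big\rceil \tag{13}$$
makes $\hat\pi$ an $\varepsilon$-optimal policy with probability at least $1-\delta$.

*Proof.* Let $X:=256n^5mH$ and $\Lambda:=\log(mp/(\varepsilon\delta))$. By (3) and (12), it suffices that
$$N\ge2^{14}n^4m\,X^{4n-2}(\iota+2)/\varepsilon^2.$$
For $N$ as in (13) and $C\ge3$, we have $\iota+2=O(n^3mp\,\Lambda\log(nH)\log C)$. Since $n^7m^2\log(nH)\le X^2$, the right side above is $O(\log C)\,X^{4n}p\Lambda/\varepsilon^2$. This is at most $N$ when $C$ is large. ∎

Corollary V.2 answers the first part of Problem 1 affirmatively. The dependence on the number of outputs is nearly linear. Moreover, the experiments do not depend on $R$, so one data set serves every reward.

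## VI. Limits of Performance for Adaptive Experiments

We turn to (Ch3). Example 1 does not bound $N^\star$, because episodes of length $H$ distinguish its two systems at a cost independent of $H$. We need systems whose slow dynamics stay hidden in long experiments. Our construction joins a combination lock, as in [4], to a slowly advancing chain, in the spirit of [15].

**Theorem VI.1** ***(Lower Bound).*** There are absolute constants $c,c_0>0$ such that, if $n\ge7$, $H\ge c_0n$, $p\ge11n\log H$, and $0<\varepsilon\le1/720$, then
$$N^\star(n,m,p,H,\varepsilon)\ge\frac c{\varepsilon^2}\Big(\frac{mH^2}{400\,n^2}\Big)^{\lfloor(n-4)/3\rfloor}. \tag{14}$$

*Proof.* Set
$$k:=\lfloor(n-4)/3\rfloor,\qquad\nu:=\lceil16k\log H\rceil,\qquad\alpha:=8k/H,\qquad\gamma:=180\varepsilon\le1/4.$$
Label two of the inputs $0$ and $1$. The proof has five steps.

*(1 – Construction)* The outputs are two signs $+,-$ and the *cues* $(i,z)\in\{1,\dots,\nu\}\times\{0,1\}$. The reward is the fraction of the $H$ outputs that equal $+$. The states are:

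- code states $C_1,\dots,C_k$, of which $C_1$ is the initial state;
- counter states $(j,b)$, with $0\le j<k$ and $b\in\{0,1\}$;
- the states *open* and *dead*;
- two absorbing states $+$ and $-$.

This uses $3k+4\le n$ states and $2\nu+2\le p$ outputs. A system $\theta_\omega$ is specified by a secret $\omega=(\kappa,\sigma)\in\mathcal U^k\times\{0,1\}^\nu$.

At each step from a state other than $\pm$, a *bell* rings with probability $1/H$. The system then moves to $+$ or $-$ and emits that sign at this step and all later ones. The probability of $+$ is $1/2+\gamma$ from the open state and $1/2$ from the other states.

If the bell does not ring, the system emits a uniform cue $(i,z)$. With $b':=z\oplus\sigma_i$, it moves as follows.

- From $C_l$, any input other than $\kappa_l$ leads to the dead state. Input $\kappa_l$ leads to $C_{l+1}$ if $l<k$, and to $(0,b')$ if $l=k$.
- From $(j,b)$, any input other than $b$ leads to the dead state. Input $b$ leads to $(j+1,b')$ with probability $\alpha$ and to $(j,b')$ otherwise. Here $(k,b')$ means the open state.
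- The open and dead states do not change.

Let $\theta_0$ be the same system with $\gamma=0$. Its outputs depend neither on the secret nor on the inputs, so all policies have the same value $J_0$ on it.

*(2 – Value and Information)* Fix a policy $\pi$. Let $W$ be the history preceding the bell, or the whole history if the bell does not ring. Its law is the same under $\theta_0$ and under every $\theta_\omega$. Write $\mathbb E^\pi$ for expectation under this law.

Let $a_\omega$ be the conditional probability under $\theta_\omega$, given $W$, that the state is open when the bell rings. Set $a_\omega=0$ if it does not ring. Let $\ell^\star$ be the number of consecutive inputs in $W$, starting at step $k+1$, that equal $z\oplus\sigma_i$ for the preceding cue $(i,z)$. When the bell rings,
$$a_\omega=\mathbb 1\{\text{the inputs in }W\text{ begin with }\kappa\}\cdot\Pr\big(\mathrm{Bin}(\ell^\star,\alpha)\ge k\big). \tag{15}$$

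Given $W$, the sign is $+$ with probability $1/2+\gamma a_\omega$. For $0\le x\le1/4$, the relative entropy of $\mathrm{Ber}(1/2)$ with respect to $\mathrm{Ber}(1/2+x)$ is $-\frac12\log(1-4x^2)\le3x^2$. Hence the laws $\mathbb P_0^\pi$ and $\mathbb P_\omega^\pi$ of one episode satisfy
$$J_{\theta_\omega}(\pi)-J_0=\gamma\,\mathbb E^\pi\Big[a_\omega\frac{H-|W|}H\Big],\qquad\mathrm{KL}(\mathbb P_0^\pi\,\|\,\mathbb P_\omega^\pi)\le3\gamma^2\,\mathbb E^\pi[a_\omega^2]. \tag{16}$$

*(3 – Good Policies Open the Lock)* Consider the policy that knows $\omega$ and never errs. There are at least $H/4$ integers between $\lfloor H/2\rfloor$ and $\lfloor3H/4\rfloor$, and $|W|$ takes each of these values with probability at least $1/(eH)$.

For such values and large $c_0$, we have $\ell^\star=|W|-k\ge H/4$. The binomial variable in (15) then has mean at least $2k$. Its median is at least the integer part of its mean, so $a_\omega\ge1/2$. By (16), this policy exceeds $J_0$ by at least $\gamma/(32e)\ge2\varepsilon$.

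Every $\varepsilon$-optimal policy $\pi$ for $\theta_\omega$ therefore has $\gamma\,\mathbb E^\pi[a_\omega]\ge\varepsilon$. By Jensen's inequality,
$$\mathbb E^\pi[a_\omega^2]\ge180^{-2}. \tag{17}$$

*(4 – A Fixed Policy Rarely Opens the Lock)* Fix any policy $\pi$, and draw $\omega$ uniformly and independently of $W$. Generate an infinite sequence of cues in advance. Let $Z_\ell$ count the distinct indices $i$ among the cues at steps $k,\dots,k+\ell-1$.

Given the cues and $W$, the event $\ell^\star\ge\ell$ is either impossible or prescribes $Z_\ell$ bits of $\sigma$. Also, $2^{-Z_\ell}$ is the probability that a uniformly random subset $\mathcal S\subseteq\{1,\dots,\nu\}$ contains all these indices. Hoeffding's inequality gives
$$\Pr(\ell^\star\ge\ell)\le\mathbb E\,2^{-Z_\ell}=\mathbb E\,(|\mathcal S|/\nu)^\ell\le(3/4)^\ell+e^{-\nu/8}.$$

The function $\varphi(\ell):=\Pr(\mathrm{Bin}(\ell,\alpha)\ge k)^2$ is nondecreasing, vanishes at zero, and is at most $\min\{1,\binom\ell k^2\alpha^{2k}\}$. Summing by parts and using $3/4\le(7/8)^2$,
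$$\begin{aligned}\mathbb E\,\varphi(\ell^\star)&\le\sum_\ell\varphi(\ell)(3/4)^\ell+e^{-\nu/8}\\&\le\alpha^{2k}\Big(\sum_\ell\binom\ell k(7/8)^\ell\Big)^2+H^{-2k}\le65\,(7\alpha)^{2k},\end{aligned}$$
because the sum in parentheses equals $8\cdot7^k$. The code $\kappa$ is independent of $(W,\sigma)$, so (15) and $k\le n/3$ give
$$\mathbb E_\omega\mathbb E^\pi[a_\omega^2]\le65\,m^{-k}(7\alpha)^{2k}\le\beta:=65\Big(\frac{400n^2}{mH^2}\Big)^k. \tag{18}$$
Choose $c_0$ large enough that $180^2\beta\le1/6$.

*(5 – Change of Measure)* Consider a successful learner with $N$ episodes. We may assume that each episode has length $H$. Draw $\omega$ uniformly. Let $\mathbb P$ be the joint law of $\omega$, the learner's random seed, and the data when the system is $\theta_\omega$. Let $\mathbb P_0$ be their joint law when the system is $\theta_0$.

Under $\mathbb P_0$, all policies chosen by the learner are independent of $\omega$. The chain rule, (16), and (18) give
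$$\mathrm{KL}(\mathbb P_0\|\mathbb P)\le3\gamma^2\beta N.$$

Let $\mathcal E$ be the event that the returned policy is $\varepsilon$-optimal for $\theta_\omega$. Then $\mathbb P(\mathcal E)\ge2/3$. By (17), (18), and Markov's inequality, $\mathbb P_0(\mathcal E)\le1/6$. Pinsker's inequality gives $\mathrm{KL}(\mathbb P_0\|\mathbb P)\ge1/2$. Thus $N\ge1/(6\gamma^2\beta)$, which is (14). ∎

Combining the two bounds answers the second part of Problem 1.

**Corollary VI.2** ***(Order of the Exponent).*** Let $n\ge7$, $H\ge\max\{n^2,c_0n\}$, $11n\log H\le p\le(mH)^n$, and $0<\varepsilon\le1/720$. There are absolute constants $c_1,c_2>0$ such that
$$c\,\frac{(mH)^{c_1n}}{\varepsilon^2}\ \le\ N^\star\ \le\ \frac{(mH)^{c_2n}}{\varepsilon^2}\log\frac1\varepsilon.$$

*Proof.* The upper bound follows from (13) with $\delta=1/3$, since $n\le H$. For the lower bound, we may take $c_0\ge400$. Then $H^2/(400n^2)\ge H/n\ge\sqrt H$. Since $\lfloor(n-4)/3\rfloor\ge n/9$, the claim follows from (14). ∎

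In particular, no learner attains a bound $F(n,m)\,(pH/\varepsilon)^{O(1)}$ with an absolute exponent, whatever the function $F$.

## VII. Application to Control Without Resets

We now consider the setting of [3], where the learner has a single uninterrupted trajectory. As in that work, random inputs provide an approximate reset.

A *flush* applies uniform random inputs for a number of steps drawn uniformly from $\{1,\dots,\tau\}$. It acts on the state distribution through
$$\Phi:=\frac1\tau\sum_{l=1}^\tau\bar M^l,\qquad\bar M:=\frac1m\sum_{u,y}M_{uy}.$$

**Assumption 2** ***(Connectivity).*** An integer $\tau$ is known such that $\|\Phi(\xi-\xi')\|_{\mathbf 1}\le\frac12\|\xi-\xi'\|_{\mathbf 1}$ for all state distributions $\xi,\xi'$.

Such a $\tau$ exists whenever every state can be reached from every other, since $\Phi$ then converges to a rank-one matrix as $\tau$ grows. The assumption concerns random inputs only. Let $\bar\mu$ be the unique fixed distribution of $\Phi$. For a stage reward $r(u,y)\in[0,1]$, let $J_H^\star$ be the largest expected average reward over $H$ steps starting from $\bar\mu$.

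**Theorem VII.1** ***(Learning from One Trajectory).*** Let Assumptions 1 and 2 hold, let $\varepsilon,\delta\in(0,1/2)$, and let
$$H\ge\max\{4n,\ \tau\lceil\log_2(1/\varepsilon)\rceil/\varepsilon\}.$$
With $N$ as in (13), there is a controller that explores for at most
$$N\big(4n+\tau\lceil\log_2(N/\delta)\rceil\big)$$
steps and whose long-run average reward is at least $J_H^\star-3\varepsilon$ with probability at least $1-2\delta$, from any initial state.

*Proof.* Repeat the following $N$ times: perform $\lceil\log_2(N/\delta)\rceil$ flushes, then record $4n-1$ steps with uniform inputs. Conditionally on everything before these flushes, the state at the start of the recording is within $\delta/N$ of $\bar\mu$ in total variation. The joint law of the recordings is thus within $\delta$ of the law of $N$ independent episodes from $\bar\mu$. By Corollary V.2, the resulting policy $\hat\pi$ is $\varepsilon$-optimal from $\bar\mu$ with probability at least $1-2\delta$.

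Afterwards, alternate between $\lceil\log_2(1/\varepsilon)\rceil$ flushes and $H$ steps of $\hat\pi$, restarted with an empty history. Each cycle lasts at most $(1+\varepsilon)H$ steps. If $\hat\pi$ is $\varepsilon$-optimal, the conditional expected reward of each cycle is at least $H(J_H^\star-2\varepsilon)$. By the strong law for bounded martingale differences, the lower limit of the average reward is almost surely at least
$$\max\{0,J_H^\star-2\varepsilon\}/(1+\varepsilon)\ge J_H^\star-3\varepsilon.\qquad∎$$

The exploration time is polynomial in $H$ and exponential only in $n$. This is the trade-off complementary to that of [3].

**Remark 3** ***(Steady-State Values from Transient Data).*** Return to the data of Section V. Suppose that the expected stage reward of a policy at step $k$ is within $2^{1-k/\tau_0}$ of a steady-state value, for all $k$ and a known $\tau_0$. Estimate this value by the expected stage reward in $\hat\theta$ at step $\lceil\tau_0\log_2N\rceil$.

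By (12), with probability at least $1-\delta$ the error is $O(N^{-1/2}\log^{2n}N)$, simultaneously for all such policies. The constant depends only on $n,m,p,\tau_0$, and $\delta$. Under mixing and overlap assumptions alone, with no bound on the number of hidden states, the minimax rate for off-policy evaluation is polynomially slower [20].

## VIII. Conclusions

We have shown that every time-invariant POMDP with a fixed number of states can be controlled near-optimally from a number of experiments polynomial in the horizon, with no observability assumption. The required degree grows linearly with the number of states, and short experiments with random inputs attain this order. The main tool is a fundamental lemma for hidden-state systems whose error bound holds uniformly over systems and feedback policies.

Two questions remain open. The best constant in the exponent of $H$ lies between $2/3$ and $4$ by (13) and (14). Our lower bound also uses on the order of $n\log H$ outputs, so a smaller degree may be possible when the output alphabet is fixed.
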